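\documentclass[12pt]{article}

\usepackage{amsthm,amsmath,amssymb}
\usepackage[english]{babel}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\Fp{\mathbb{F}_p}
\def\OO{\mathcal{O}}
\def\g{\mathfrak{g}}

\begin{document}

\begin{center}
{\Large\bf On the Jacobian Problem for Word Maps and the\\[0.15cm]
Recognition of Bases by a Single Compact Group}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\begin{minipage}{13.5cm}
\hrule
\bigskip
\noindent{\small\bf Abstract}

\medskip
\begin{footnotesize}
\quad Let $u_1,\dots,u_d$ be elements of the free group of rank $d$, and let $k$ be an algebraically closed field of any characteristic. We prove that they form a basis if and only if the map that they define on $SL(4,k)^d$ has nowhere vanishing Jacobian. We deduce that they form a basis if and only if their values at independent Haar random elements of $SU(4)$ are again independent and Haar distributed. This answers, for tuples of maximal length, the question of Puder and Parzanchevski on whether measure preservation can be tested on a single compact Lie group. Any compact simple group not of type $A_1$, $A_2$ or $G_2$ may replace $SU(4)$. We also show that the criterion has no approximate version, and that twisted cohomology in dimension four recognizes the product structures on a handlebody.
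\end{footnotesize}
\bigskip
\hrule
\end{minipage}
\end{center}

\section*{Introduction}

Elements $u_1,\dots,u_r$ of the free group $F$ of rank $d$ define, for every group $G$, a word map $G^d\longrightarrow G^r$. When they are part of a basis of $F$ and $G$ is compact, this map carries Haar measure to Haar measure. The converse, with $G$ running over all finite groups, was proved by Puder \cite{Pu} for $r\geq d-1$ and by Puder and Parzanchevski \cite{PP} in general. Their test groups are symmetric groups whose degree grows with the length of the words; see \cite{EPS} for related work on $GL(N,q)$, again with $N$ unbounded. One of the open problems at the end of \cite{PP} asks whether a single compact Lie group, such as $SU(2)$, can do the work of this infinite family.

For $r=d$ the question leads to a Jacobian problem. Birman \cite{Bi} showed that $u_1,\dots,u_d$ form a basis exactly when their matrix of Fox derivatives is invertible over the group ring $\Z[F]$. For noncommutative polynomial maps, Pascoe \cite{Pa} and Augat \cite{Au} proved inverse function theorems whose hypotheses involve matrices of all sizes. No fixed size can be enough in that setting, because $n\times n$ matrices satisfy polynomial identities. For the same reason the representations of a fixed dimension see only a proper quotient of $\Z[F]$ when $d\geq2$, so Birman's theorem does not decide whether a fixed size is enough for words.

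Here we prove that size four is enough, whatever the rank of $F$ and the length of the words. If the word map of $u_1,\dots,u_d$ on $SL(4,k)^d$ has nowhere vanishing Jacobian, then these words form a basis (Theorem \ref{jacobian}). This is true even in positive characteristic, where the polynomial analogue fails for $x-x^p$. It follows that $d$ words form a basis if and only if their word map preserves the Haar measure of $SU(4)^d$ (Theorem \ref{haar}). Thus for $r=d$ a single compact Lie group does suffice, and the same group serves for all $d$. We do not settle the case $r<d$, which contains the question about one word, and our method does not reach $SU(2)$, $SU(3)$ or $G_2$.

The proof has two steps. The first passes from a nonsingular derivative in size $2n$ to injectivity in size $n$. This device comes from free analysis (see \cite{HKM,Pa}), and we apply it over arbitrary commutative rings. The second step solves the equations $u_i=\gamma_i$, for suitable $\gamma_i$, inside a congruence subgroup which maps onto $F$. The solution then gives an inverse by words. This use of congruence conditions is in the spirit of the work of Grothendieck \cite{Gr} and Lubotzky \cite{Lu} on recovering a group from its integral representations.

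Section \ref{fox} fixes the notation and relates the Jacobian to Fox calculus, and Section \ref{congruence} provides the congruence subgroups. The inverse is built in Section \ref{inverse}. Sections \ref{secJac} and \ref{secHaar} contain the theorems on the Jacobian and on Haar measure. Section \ref{comments} gives two applications, together with examples which show the limits of these theorems.

\section{Representation Varieties and the Fox Jacobian}
\label{fox}

Throughout, $F$ is the free group on $x_1,\dots,x_d$ with $d\geq1$, and $\varphi$ is the endomorphism of $F$ given by $\varphi(x_i)=u_i$. We denote by $A$ the integer matrix whose $(i,j)$ entry is the exponent sum of $x_j$ in $u_i$. For any group $G$ we identify $\Hom(F,G)$ with $G^d$, so that the word map becomes
$$
\Phi:G^d\longrightarrow G^d,\qquad \Phi(\rho)=\rho\circ\varphi .
$$
These maps commute with the maps induced by homomorphisms $G\longrightarrow G'$.

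Let $R$ be a commutative ring and let $M$ be an $R[F]$-module which is free of finite rank over $R$. A \emph{cocycle} is a map $c:F\longrightarrow M$ with $c(gh)=c(g)+g\,c(h)$. Since $F$ is free, the values $c(x_1),\dots,c(x_d)$ are arbitrary and determine $c$. Hence there is an $R$-linear map
$$
L_M:M^d\longrightarrow M^d,\qquad
\big(c(x_1),\dots,c(x_d)\big)\longmapsto\big(c(u_1),\dots,c(u_d)\big).
$$
It is the matrix of Fox derivatives $\partial u_i/\partial x_j\in\Z[F]$, acting on $M^d$.

\begin{lemma}\label{basic}
The maps $L_M$ have the following properties.
\begin{enumerate}
\item If $F$ acts trivially on $M$ and $M$ has rank $m$, then $\det L_M=(\det A)^m$.
\item If $L_M$ is injective, then so is $L_{M'}$ for every submodule $M'$ of $M$ which is free of finite rank over $R$.
\item If $L_M$ is injective, then every vector of $M$ fixed by $u_1,\dots,u_d$ is fixed by $F$.
\end{enumerate}
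\end{lemma}

\begin{proof}
1) Cocycles are homomorphisms in this case, so $L_M=A\otimes\mathrm{id}_M$.

2) The map $L_{M'}$ is a restriction of $L_M$.

3) If $v$ is such a vector, the cocycle $c(g)=gv-v$ vanishes at every $u_i$. By injectivity it vanishes at every $x_j$.
\end{proof}

Now let $G$ be a Lie group or a linear algebraic group, with Lie algebra $\g$, and identify all its tangent spaces with $\g$ by right translations. The \emph{Jacobian} of $\Phi$ is the function $J_G(\rho)=\det d\Phi_\rho$ on $G^d$. It is a regular function when $G$ is algebraic. The next observation goes back to Weil \cite{We}.

\begin{lemma}\label{differential}
Let $\g_\rho$ denote $\g$ with the action $\Ad\circ\rho$ of $F$. Then $d\Phi_\rho=L_{\g_\rho}$.
\end{lemma}

\begin{proof}
A tangent vector at $\rho$ is a first order deformation $g\mapsto(1+\epsilon\,c(g))\rho(g)$ of the homomorphism $\rho$, where $\epsilon^2=0$ and $c(g)\in\g$. Multiplicativity says that $c(gh)=c(g)+\Ad\rho(g)\,c(h)$. The coordinates of this vector are the $c(x_j)$, and those of its image are the $c(u_i)$.
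\end{proof}

Two classical results will be used. The first is that $F$ is Hopfian: each surjective endomorphism of $F$ is an automorphism \cite[Prop.\ I.3.5]{LS}. The second is the Ax--Grothendieck theorem.

\begin{theo}[\cite{Ax}]\label{ax}
Let $X$ be an algebraic variety over an algebraically closed field of any characteristic. A morphism $X\longrightarrow X$ which is injective on points is surjective.
\end{theo}

\section{Some Congruence Subgroups}
\label{congruence}

In this section $\OO$ is one of the rings $\Z$ and $\Fp[t]$. It is a principal ideal domain all of whose proper quotients are finite. For $0\neq N\in\OO$ we write $\Gamma(N)$ for the kernel of $SL(2,\OO)\longrightarrow SL(2,\OO/N\OO)$.

\begin{prop}\label{retract}
There exist $0\neq N\in\OO$ and homomorphisms $\tau:F\longrightarrow\Gamma(N)$ and $\pi:\Gamma(N)\longrightarrow F$ such that $\pi\circ\tau=\mathrm{id}_F$.
\end{prop}

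\begin{proof}
We use the amalgams
$$
SL(2,\Z)=\Z/4\ast_{\Z/2}\Z/6,\qquad
SL(2,\Fp[t])=SL(2,\Fp)\ast_{B(\Fp)}B(\Fp[t]),
$$
where $B$ stands for the upper triangular subgroup (see \cite[I.4.2 and II.1.6]{Se}). The group $\Gamma(N)$ acts on the tree of the amalgam, and so it maps onto the fundamental group of the quotient graph \cite[I.5.4]{Se}. Let $Q=SL(2,\OO)/\Gamma(N)$. A vertex or edge group of the amalgam, with image $S$ in $Q$, gives $|Q|/|S|$ vertices or edges of the quotient graph. This allows us to compute the first Betti number $b$ of that graph.

If $\OO=\Z$ and $N\geq3$, the three finite groups embed in $Q$ and $|Q|\geq N$. Hence
$$
b=1+|Q|\left(\frac12-\frac14-\frac16\right)\geq1+\frac{N}{12}.
$$
If $\OO=\Fp[t]$ and $N=t^m$ with $m\geq2$, the image of the edge group has order $p(p-1)$. The images of the vertex groups have orders $p(p^2-1)$ and $(p-1)p^m$. In particular $|Q|\geq(p-1)p^m$, and
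$$
b=1+\frac{|Q|}{p-1}\left(\frac1{p+1}-\frac1{p^m}\right)\geq\frac{p^m}{p+1}.
$$

In both cases $N$ can be chosen with $b\geq d$, which gives a surjection $\pi:\Gamma(N)\longrightarrow F$. We define $\tau$ by sending each $x_i$ to one of its preimages.
\end{proof}

\section{Towards an Inverse of $\varphi$}
\label{inverse}

Given a commutative ring $R$ and two representations $\rho,\sigma:F\longrightarrow SL(2,R)$, let $M(\rho,\sigma)$ be the module of $2\times2$ matrices over $R$ with the action
$$
g\cdot X=\rho(g)\,X\,\sigma(g)^{-1}.
$$
We put $\Delta(\rho,\sigma)=\det L_{M(\rho,\sigma)}$. This is a polynomial with integer coefficients, independent of $R$, in the entries of the $2d$ matrices $\rho(x_j)$ and $\sigma(x_j)$. Both of our main theorems rest on the following one.

\begin{theo}\label{main}
Let $k$ be an algebraically closed field. If $\Delta(\rho,\sigma)\neq0$ for all $\rho,\sigma\in SL(2,k)^d$, then $\varphi$ is an automorphism.
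\end{theo}

For the rest of the section we assume the hypothesis of this theorem. If $k$ has characteristic zero we put $P=\OO=\Z$. If it has characteristic $p$ we put $P=\Fp$ and $\OO=\Fp[t]$. We first show that $\Phi$ is injective over every $P$-algebra, and then that it is surjective over $\OO$.

\subsection{Injectivity over Commutative Rings}

\begin{lemma}\label{doubling}
Let $\rho,\sigma\in SL(2,R)^d$. If $\Phi(\rho)=\Phi(\sigma)$ and $\Delta(\rho,\sigma)$ is a unit of $R$, then $\rho=\sigma$.
\end{lemma}

\begin{proof}
An element $g\in F$ fixes the identity matrix $I\in M(\rho,\sigma)$ exactly when $\rho(g)=\sigma(g)$. Thus every $u_i$ fixes $I$. The map $L_{M(\rho,\sigma)}$ is invertible, so Lemma \ref{basic}(3) shows that all of $F$ fixes $I$.
\end{proof}

\begin{prop}\label{injective}
For every commutative $P$-algebra $R$, the map $\Phi$ is injective on $SL(2,R)^d$.
\end{prop}

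\begin{proof}
Every element of $SL(2,k)$ is a product of elementary matrices. Multiplying their off-diagonal entries by a parameter, we join any point of $SL(2,k)^{2d}$ to $(I,\dots,I)$ by a polynomial map defined on $k$. Along this map $\Delta$ is a polynomial in one variable with no roots, hence a constant. By Lemma \ref{basic}(1) we obtain
\begin{equation}\label{constant}
\Delta=(\det A)^4
\end{equation}
at every point of $SL(2,k)^{2d}$.

The ring $P[a,b,c,e]/(ae-bc-1)$ is a free $P$-module, with the monomials not divisible by $ae$ as a basis. Therefore the coordinate ring of $SL(2)^{2d}$ over $P$ embeds in the coordinate ring over $k$. The latter is reduced. So (\ref{constant}) is an identity in the coordinate ring over $P$, and it holds over every commutative $P$-algebra.

We claim that $\det A$ is a unit of $P$. In characteristic $p$ this follows from (\ref{constant}), since $\Delta\neq0$. In characteristic zero, Lemma \ref{doubling} shows that $\Phi$ is injective on $SL(2,k)^d$. On tuples of diagonal matrices $\Phi$ is the homomorphism
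$$
(k^*)^d\longrightarrow(k^*)^d,\qquad
(z_j)_j\longmapsto\Big(\prod_j z_j^{A_{ij}}\Big)_i .
$$
Its kernel has order $|\det A|$, so $\det A=\pm1$.

Hence $\Delta(\rho,\sigma)$ is a unit for all $\rho,\sigma\in SL(2,R)^d$, and Lemma \ref{doubling} applies.
\end{proof}

\subsection{Surjectivity on Congruence Subgroups}

\begin{prop}\label{surjective}
Let $0\neq N\in\OO$ and $\tau\in\Gamma(N)^d$. Then there exists $\rho\in\Gamma(N)^d$ with $\Phi(\rho)=\tau$.
\end{prop}

\begin{proof}
Let $E$ be the field of fractions of $\OO$, and let $\overline E$ be an algebraic closure of $E$. By Proposition \ref{injective} and Theorem \ref{ax}, there is $\rho\in SL(2,\overline E)^d$ with $\Phi(\rho)=\tau$. We apply Proposition \ref{injective} to further rings in order to locate $\rho$.

\smallskip
1) \emph{The entries of $\rho$ lie in $E$.} The ring homomorphisms $a\mapsto a\otimes1$ and $a\mapsto1\otimes a$ from $\overline E$ to $R=\overline E\otimes_E\overline E$ agree on $E$. So they send $\rho$ to two points of $SL(2,R)^d$ with the same image under $\Phi$, and these points are equal. Thus each entry $a$ of $\rho$ satisfies $a\otimes1=1\otimes a$. This is impossible if $1$ and $a$ are linearly independent over $E$, so $a\in E$.

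\smallskip
2) \emph{The entries of $\rho$ lie in $\OO$.} Let $q$ be a prime element of $\OO$, and let $\OO_q\subset E_q$ be the completions at $q$. For each $m\geq1$, the map $\Phi$ is injective on the finite set $SL(2,\OO/q^m\OO)^d$, hence bijective. The preimages of the reductions of $\tau$ are unique, so they are compatible as $m$ varies. Their limit is a point $\rho_q\in SL(2,\OO_q)^d$ with $\Phi(\rho_q)=\tau$. Injectivity over $E_q$ gives $\rho=\rho_q$. The entries of $\rho$ are therefore integral at every prime, and they belong to $\OO$.

\smallskip
3) \emph{The reduction of $\rho$ modulo $N$ is trivial.} Over $\OO/N\OO$, the map $\Phi$ sends both this reduction and the trivial representation to the trivial representation. Hence they coincide.
\end{proof}

\subsection{The Inverse}

\begin{proof}[Proof of Theorem \ref{main}]
Take $N$, $\tau$ and $\pi$ as in Proposition \ref{retract}. By Proposition \ref{surjective} there is a homomorphism $\rho:F\longrightarrow\Gamma(N)$ with $\rho\circ\varphi=\tau$. The endomorphism $\psi=\pi\circ\rho$ of $F$ satisfies
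$$
\psi\circ\varphi=\pi\circ\tau=\mathrm{id}_F .
$$
In particular $\psi$ is surjective. Since $F$ is Hopfian, $\psi$ is an automorphism, and so is $\varphi=\psi^{-1}$.
\end{proof}

\section{The Jacobian Problem}
\label{secJac}

To apply Theorem \ref{main} to a group $G$, it is enough to find the modules $M(\rho,\sigma)$ inside its Lie algebra. We consider two kinds of groups:
\begin{itemize}
\item[a)] $G=SL(n,k)$, where $n\geq4$ and $k$ is any algebraically closed field;
\item[b)] $G$ is a connected simple algebraic group over $k=\C$ whose type is not $A_1$, $A_2$ or $G_2$.
\end{itemize}

\begin{lemma}\label{embedding}
Let $G$ be as in a) or b). There is a homomorphism $\iota:SL(2,k)\times SL(2,k)\longrightarrow G$ such that $\g$, with the action $\Ad\circ\iota$, contains the module of $2\times2$ matrices with the action $(a,b)\cdot X=aXb^{-1}$.
\end{lemma}

\begin{proof}
In case a), let $\iota(a,b)$ be the block diagonal matrix with blocks $a$, $b$ and $I_{n-4}$. The matrices supported on the block $(1,2)$ form the required submodule.

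In case b), the Dynkin diagram of $G$ contains a subdiagram of type $A_3$ or $B_2$. Hence $\g$ contains $\mathfrak{sl}_4$ or $\mathfrak{sp}_4$. For $\mathfrak{sl}_4$ we use the blocks above. For $\mathfrak{sp}_4$ we write $\C^4=V\oplus V'$ as an orthogonal sum of symplectic planes. Under $\mathfrak{sl}(V)\oplus\mathfrak{sl}(V')$ we have
$$
\mathfrak{sp}_4\cong\mathrm{Sym}^2(V\oplus V')
=\mathrm{Sym}^2V\oplus\mathrm{Sym}^2V'\oplus(V\otimes V'),
$$
and $V\otimes V'\cong\Hom(V',V)$ because $V'$ is self-dual. In either case the inclusion of $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$ in $\g$ integrates to a homomorphism $\iota$, since $SL(2,\C)\times SL(2,\C)$ is simply connected.
\end{proof}

\begin{theo}\label{jacobian}
Let $G$ be as in a) or b). The words $u_1,\dots,u_d$ form a basis of $F$ if and only if the Jacobian $J_G$ has no zero on $G^d$.
\end{theo}

\begin{proof}
If they form a basis, then $\Phi$ is an automorphism of the variety $G^d$, and its Jacobian has no zero.

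Conversely, assume that $J_G$ has no zero, and let $\rho,\sigma\in SL(2,k)^d$. Define $\theta:F\longrightarrow G$ by $\theta(g)=\iota(\rho(g),\sigma(g))$. By Lemma \ref{differential} the map $L_{\g_\theta}$ is injective, and by Lemma \ref{embedding} the module $\g_\theta$ contains $M(\rho,\sigma)$. Lemma \ref{basic}(2) gives $\Delta(\rho,\sigma)\neq0$. Theorem \ref{main} now shows that $\varphi$ is an automorphism.
\end{proof}

\section{Word Maps which Preserve Haar Measure}
\label{secHaar}

Let $K$ be a compact connected Lie group and let $\mu$ be the Haar probability measure of $K^d$. The measure $\nu=\Phi_*\mu$ is the joint law of $u_1,\dots,u_d$ when the letters are independent Haar random elements of $K$. Since $\mu$ is right invariant, $|J_K|$ is the factor by which $\Phi$ changes volume locally.

\begin{lemma}\label{diffeo}
Assume that $K$ is semisimple and that $\nu\leq C\mu$ for some constant $C$. Then $\Phi$ is a diffeomorphism of $K^d$.
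\end{lemma}

\begin{proof}
Suppose that $J_K(\rho)\neq0$. Every small enough open neighborhood $U$ of $\rho$ is mapped diffeomorphically onto its image, and
$$
\mu(U)\leq\nu(\Phi(U))\leq C\mu(\Phi(U))=C\int_U|J_K|\,d\mu .
$$
Shrinking $U$, we get $|J_K(\rho)|\geq1/C$. Hence the set where $J_K\neq0$ is both open and closed. It is not empty, for otherwise Sard's theorem would give $\mu(\Phi(K^d))=0$, whereas $\nu(\Phi(K^d))=1$.

Thus $\Phi$ is a local diffeomorphism of the compact connected manifold $K^d$, and so it is a covering. It induces an injective endomorphism of $\pi_1(K^d)$, whose index is the number of sheets. This group is finite because $K$ is semisimple, so there is only one sheet.
\end{proof}

\begin{theo}\label{haar}
Let $K$ be a compact connected Lie group whose Lie algebra has a simple ideal not of type $A_1$, $A_2$ or $G_2$, for instance $SU(4)$ or $SO(5)$. For any $d$ and any $u_1,\dots,u_d\in F$, the following are equivalent:
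\begin{enumerate}
\item $u_1,\dots,u_d$ form a basis of $F$.
\item $\Phi$ preserves the Haar measure of $K^d$.
\item The Fourier coefficients of $\nu$ vanish at all but finitely many irreducible representations of $K^d$.
\end{enumerate}
\end{theo}

\begin{proof}
The automorphisms of $F$ are generated by permutations of the letters, the inversion of one letter, and the substitution $x_1\mapsto x_1x_2$. Each of these preserves $\mu$, so 1) implies 2). It is clear that 2) implies 3).

Assume 3). This condition passes to every quotient $\overline K$ of $K$, because the Fourier coefficients of the corresponding measure on $\overline K^d$ are among those of $\nu$. So we may suppose that $K$ is simple and not of type $A_1$, $A_2$ or $G_2$. Its complexification $G$ is then as in case b) of Section \ref{secJac}. Moreover $K^d$ is Zariski dense in $G^d$, and $J_K$ is the restriction of $J_G$.

By the Peter--Weyl theorem we have $\nu=f\mu$, where $f$ is a finite sum of matrix coefficients. Thus $f$ is bounded and extends to a regular function on $G^d$. By Lemma \ref{diffeo}, $\Phi$ is a diffeomorphism of $K^d$, and the change of variables formula gives
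$$
f(\Phi(\rho))\,|J_K(\rho)|=1\qquad\text{for all }\rho\in K^d.
$$
The real function $J_K$ has constant sign, since $K^d$ is connected. Hence the regular function $(f\circ\Phi)\,J_G$ is identically $1$ or identically $-1$ on $K^d$. By Zariski density the same is true on $G^d$. Therefore $J_G$ has no zero on $G^d$, and 1) follows from Theorem \ref{jacobian}.
\end{proof}

\section{Comments and Applications}
\label{comments}

\subsection{Words which Preserve Measure in One Variable}

Put $F_0=\langle x_2,\dots,x_d\rangle$. The following fact is well known, and we include its short proof.

\begin{lemma}\label{oneletter}
If $w,x_2,\dots,x_d$ is a basis of $F$, then $w=a\,x_1^{\pm1}\,b$ with $a,b\in F_0$.
\end{lemma}

\begin{proof}
Write $w=avb$, where $a,b\in F_0$ and the reduced word $v$ begins and ends with letters $x_1^{\pm1}$. For $n\neq0$, the reduced form of $v^n$ also begins and ends with such letters, and it contains at least as many of them as $v$. Since $v$ and $F_0$ generate $F$, we can write
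$$
x_1=b_0v^{n_1}b_1\cdots v^{n_s}b_s,
$$
with $s\geq1$, $n_i\neq0$, $b_i\in F_0$, and $b_i\neq1$ for $0<i<s$. There is no cancellation between consecutive factors. So $v$ contains only one letter $x_1^{\pm1}$.
\end{proof}

\begin{cor}
Let $K$ be as in Theorem \ref{haar} and let $w\in F$. The map $g\mapsto w(g,g_2,\dots,g_d)$ preserves the Haar measure of $K$ for almost all $(g_2,\dots,g_d)\in K^{d-1}$ if and only if $w=a\,x_1^{\pm1}\,b$ with $a,b\in F_0$.
\end{cor}

\begin{proof}
Words of this form clearly have the property. Conversely, Fubini's theorem shows that the word map of $(w,x_2,\dots,x_d)$ preserves $\mu$. Theorem \ref{haar} and Lemma \ref{oneletter} give the result.
\end{proof}

\subsection{Product Structures on Handlebodies}

Sutured manifolds which look like products to twisted homology are studied in \cite{FK}, where the dimension of the representations is not restricted. For handlebodies, Theorem \ref{main} recognizes the true products in dimension four, whatever the genus.

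\begin{cor}
Let $W$ be a handlebody of genus $d\geq1$. Let $S\subset\partial W$ be a compact connected surface with nonempty boundary and $\chi(S)=\chi(W)$. Then $(W,S)$ is homeomorphic to $(S\times[0,1],S\times\{0\})$ if and only if
$$
H^*\big(W,S;M(\rho,\sigma)\big)=0
$$
for all representations $\rho,\sigma:\pi_1(W)\longrightarrow SL(2,\C)$.
\end{cor}

\begin{proof}
The cohomology of a product pair vanishes. For the converse, note that $\pi_1(S)$ and $\pi_1(W)$ are both free of rank $d$. After a choice of bases, the inclusion induces an endomorphism $\varphi$ of $F$. Replacing $S$ and $W$ by wedges of $d$ circles, we see that $H^*(W,S;M)$ is the cohomology of the two-term complex $L_M:M^d\longrightarrow M^d$. So the hypothesis says that $\Delta$ has no zero. By Theorem \ref{main}, the map $\pi_1(S)\longrightarrow\pi_1(W)$ is an isomorphism. A compact orientable irreducible $3$-manifold is a product over any compact connected boundary surface, other than a disc or a sphere, whose inclusion induces an isomorphism of fundamental groups \cite[Theor.\ 10.2]{He}.
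\end{proof}

\subsection{Word Maps which Almost Preserve Measure}

Our last result shows that exact preservation of measure cannot be weakened to approximate preservation in Theorem \ref{haar}. It also shows that the complex group cannot be replaced by its compact form in Theorem \ref{jacobian}.

\begin{prop}
Let $K$ be a compact connected Lie group, let $d\geq2$ and let $\delta>0$. There are words $u_1,\dots,u_d$ which do not form a basis of $F$, such that $\Phi$ is a diffeomorphism of $K^d$ and $|J_K-1|<\delta$ everywhere.
\end{prop}

\begin{proof}
Embed $K$ in $U(n)$ and use the operator norm. By a theorem of Thom \cite{Th}, there is a nontrivial word $v_0$ in $x_1,x_2$ with $\|v_0(a,b)-I\|\leq1/16$ for all $a,b\in U(n)$. Evaluating it at scalar matrices, we see that $v_0$ lies in the commutator subgroup $F'$. Define
$$
v_{m+1}=[v_m,\,x_1v_mx_1^{-1}],\qquad\text{where } [a,b]=aba^{-1}b^{-1}.
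$$
Maximal cyclic subgroups of $F$ are malnormal, so an element which commutes with its conjugate by $x_1$ is a power of $x_1$. By induction every $v_m$ is nontrivial. Also $v_m\in F''$ for $m\geq1$.

Let $\varepsilon_m$ be the supremum of $\|v_m-I\|$ on $K^2$. Let $\lambda_m$ be the supremum of the norms of the derivatives of $v_m$ along tangent vectors whose two components have norm at most $1$. The corresponding quantities for $x_1v_mx_1^{-1}$ are at most $\varepsilon_m$ and $\lambda_m+2\varepsilon_m$. From the identity
$$
[a,b]-I=\big((a-I)(b-I)-(b-I)(a-I)\big)\,a^{-1}b^{-1}
$$
we obtain
$$
\varepsilon_{m+1}\leq2\varepsilon_m^2,\qquad
\lambda_{m+1}\leq8\varepsilon_m(\lambda_m+\varepsilon_m)\leq\tfrac12(\lambda_m+\varepsilon_m).
$$
Both sequences tend to zero. Hence the word maps of $(x_1v_m,x_2,\dots,x_d)$ converge to the identity of $K^d$ in the $C^1$ topology. For large $m$ they are diffeomorphisms with $|J_K-1|<\delta$.

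Suppose that one of these tuples, with $m\geq1$, were a basis. The word $x_1v_m$ involves only $x_1$ and $x_2$. By Lemma \ref{oneletter} and a comparison of exponent sums, we would have $v_m=x_1^{-1}x_2^sx_1x_2^{-s}$ with $s\neq0$. This element has nontrivial image in the metabelian group $\Z\wr\Z$, which contradicts $v_m\in F''$.
\end{proof}

\end{document}
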